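\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\setlist[enumerate,1]{label={(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bk}{\backslash}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title[Slow growth away from the highest root]{Slow Growth of Zariski Dense Discrete Subgroups of $\SL_n(\R)$ Away from the Highest Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a Zariski dense discrete subgroup of $\SL_n(\R)$, $n\geq 3$, of infinite covolume. We prove that its growth indicator function satisfies $\psi_\Gamma(v)\leq\max\{\rho(v),nv_1\}$. Thus the slow growth bound $\psi_\Gamma\leq\rho$ holds, with no hypothesis on the limit cone, outside an explicit cone of angular radius $O(1/n)$ around the highest root. It follows that $\Gamma$ has at most $T^{n(n-1)/2+o(1)}$ elements of norm at most $T$, the square root of the count for a lattice, and that for $n\geq7$ its critical exponent is at most half that of a lattice.
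\end{abstract}

\subjclass[2020]{22E40, 37A35, 58C40}
\maketitle

\section{Introduction}

Let $G=\SL_n(\R)$ with $n\geq3$ and let $\Gamma\subset G$ be a discrete subgroup. This article asks how fast $\Gamma$ can grow without being a lattice.

We write $\fa=\{v\in\R^n\colon\sum v_i=0\}$, with its Euclidean norm, and $\fa_+=\{v\in\fa\colon v_1\geq\dots\geq v_n\}$. The Cartan projection $\mu_+(g)\in\fa_+$ lists the logarithms of the singular values of $g$. The critical exponent $\delta_\Gamma$ is the abscissa of convergence of $\sum_\gamma e^{-s\|\mu_+(\gamma)\|}$. Its directional version is Quint's growth indicator function \cite{Qui02},
\[
\psi_\Gamma(v)=\|v\|\inf_{\mathcal C\ni v}\inf\Big\{s\in\R\colon\sum_{\gamma\in\Gamma,\ \mu_+(\gamma)\in\mathcal C}e^{-s\|\mu_+(\gamma)\|}<\infty\Big\},
\]
where $\mathcal C$ ranges over open cones. A lattice has $\psi_\Gamma=2\rho$ and $\delta_\Gamma=2\|\rho\|$, where $2\rho(v)=\sum_{i<j}(v_i-v_j)$.

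Half of this rate is a natural threshold: by Lutsko, Weich, and Wolf \cite{LWW}, $L^2(\Gamma\bk G)$ is tempered exactly when $\psi_\Gamma\leq\rho$. Wolf \cite{Wol25} derived this inequality from assumptions on the position of the limit cone of $\Gamma$. Our main theorem shows that in nearly all directions Zariski density alone is enough.

\begin{theorem}\label{thm:main}
Let $\Gamma\subset\SL_n(\R)$, $n\geq3$, be a Zariski dense discrete subgroup which is not a lattice. Then
\[
\psi_\Gamma(v)\leq\max\{\rho(v),\ n\min(v_1,-v_n)\}\quad\text{for all}\quad v\in\fa_+.
\]
\end{theorem}

The group need not be finitely generated or contained in a lattice. The second term in the maximum exceeds the first only on the cone
\[
\mathcal E_n=\Big\{v\in\fa_+\colon n|v_1+v_n|+\sum_{1<i<j<n}(v_i-v_j)<v_1-v_n\Big\},
\]
which lies within angle $O(1/n)$ of the highest root $\vartheta=(1,0,\dots,0,-1)$. So $\psi_\Gamma\leq\rho$ outside $\mathcal E_n$. This gives criteria for finite covolume with threshold exactly one half.

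\begin{corollary}\label{cor:half}
A Zariski dense discrete subgroup $\Gamma\subset\SL_n(\R)$, $n\geq3$, is a lattice as soon as one of the following holds.
\begin{enumerate}
\item $n\geq7$ and $\delta_\Gamma>\|\rho\|$.
\item $\displaystyle\limsup_{T\to\infty}\frac{\log\#\{\gamma\in\Gamma\colon\|\gamma\|\leq T\}}{\log T}>\frac{n(n-1)}2$.
\item $\psi_\Gamma(v)>\rho(v)$ for some $v\in\fa_+$ with $v_1=v_2$ or $v_{n-1}=v_n$, for instance for some $v$ on an extremal ray of $\fa_+$.
\end{enumerate}
\end{corollary}

For a lattice the limit in (ii) is $n(n-1)$ \cite{DRS}. Zariski density cannot be dropped: for $\SL_{n-1}(\Z)\ltimes\Z^{n-1}$ the limit is $(n-1)^2$.

We do not decide whether $\psi_\Gamma\leq\rho$ also holds inside $\mathcal E_n$, nor whether the thresholds in Corollary~\ref{cor:half} are attained.

\subsection{Spectral theory}
Let $K=\mathrm{SO}(n)$ and let $\Delta$ be the Laplacian of $\Gamma\bk G/K$, for the metric that induces our norm on $\fa$. The real part of the joint spectrum of the invariant differential operators is controlled by a single functional $\mu_\Gamma$ \cite{LWW,Wol25}, see Subsection~\ref{ss:mu}. In the course of the proof we determine its direction.

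\begin{theorem}\label{thm:spec}
For $\Gamma$ as in Theorem~\ref{thm:main} there is $c\in[0,\frac12]$ with $\mu_\Gamma=c\,\vartheta$. In particular $\min\sigma(\Delta)=\|\rho\|^2-2c^2\geq\|\rho\|^2-\frac12$.
\end{theorem}

\subsection{Related results}

\subsubsection{Property (T)}
A gap below the growth of a lattice was found by Corlette \cite{Cor90} for rank one groups with Property (T), and by Leuzinger \cite{Leu03} and Quint \cite{Qui03} in higher rank. The form given by Lee and Oh \cite[Theorem~7.1]{LO} says that every discrete $\Gamma\subset G$ of infinite covolume satisfies
\begin{equation}\label{eq:gap}
\psi_\Gamma(v)\leq2\rho(v)-\frac12\sum_{i\leq n/2}(v_i-v_{n+1-i}).
\end{equation}
This lowers the critical exponent of a lattice by a fraction $O(1/n)$, where Corollary~\ref{cor:half} gives $1/2$.

\subsubsection{Slow growth}
The bound $\psi_\Gamma\leq\rho$ was proved for Hitchin subgroups by Edwards and Oh \cite{EO}, and conjectured for Borel Anosov subgroups by Kim, Minsky, and Oh \cite{KMO}. For $n\geq4$ the conjecture was proved in \cite{LWW} and then generalized in \cite{Wol25}. Fr\k{a}czyk and Oh \cite{FO} constructed Zariski dense subgroups of infinite covolume in $\mathrm{SO}(n,2)$ that violate the bound. Their excess growth also occurs in the direction of a root.

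\subsubsection{Measure rigidity}
Fr\k{a}czyk and Lee \cite{FL} used the high entropy method of Einsiedler and Katok \cite{EK} to show that a Zariski dense discrete subgroup of $G$ with a finite Bowen--Margulis--Sullivan measure is a lattice. This is the closest predecessor of our argument. In our setting no finite measure invariant under the diagonal group is available, and we apply the method to measures that escape to infinity.

\subsection{Idea of the proofs and outline of the article}
After the preliminaries in Section~\ref{sec:prelim}, we choose in Section~\ref{sec:walk} a Zariski dense random walk on $\Gamma$ whose drift is close to $v$ and whose entropy is close to $\psi_\Gamma(v)$. A theorem of Ledrappier and Lessa \cite{LL} splits this entropy into partial dimensions $d_{ij}\in[0,1]$, one for each root. The splitting depends on an ordering of the roots, which is determined by an auxiliary vector $x\in\fa$.

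In Section~\ref{sec:entropy} we push the associated measure on $\Gamma\bk G$ to infinity in the direction $x$ and record its local entropies $D_{ij}\geq d_{ij}$. We show that $d_{ij},d_{jk}>0$ implies $D_{ik}=1$. This is the commutator principle of \cite{EK}, and we prove it with Hochman's multiscale use of the central limit theorem \cite{Hoc}. Since the walk has nearly maximal entropy, $D_{ij}$ is close to $d_{ij}$. Hence the relation $d_{ij}>0$ is transitive.

Section~\ref{sec:proofs} is combinatorial. We follow this transitive relation as $x$ varies. Zariski density prevents it from having equivalence classes of three or more elements, and this leads to the theorems. Wolf's theorem on the directions where $\psi_\Gamma=\rho+\mu_\Gamma$ is used to locate the excess growth.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For $z\in\fa$ let $e^z$ be the diagonal matrix with entries $e^{z_i}$, and let $z^+\in\fa_+$ be the decreasing rearrangement of $z$. We identify $\fa$ with its dual. Let $A=\exp\fa$, let $M\subset G$ be the group of diagonal sign matrices, and let $N^+$ and $N^-$ be the upper and lower unitriangular groups. Put $P^\pm=MAN^\pm$. Haar measure on $G$ is written $|\cdot|$, and $E_{ij}$ is a matrix unit. The opposition involution is $\iota v=(-v_n,\dots,-v_1)$.

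For $1\leq m<n$ put $\omega_m(v)=v_1+\dots+v_m$. Then
\[
\rho=\sum_m\omega_m,\qquad\sum_{i\leq m<j}(v_i-v_j)=n\omega_m(v).
\]
For $v\in\fa_+$ the sequence $\omega_m(v)$ is concave in $m$, so
\[
q(v)\coloneqq n\min(v_1,-v_n)=n\min_m\omega_m(v).
\]
From now on $\Gamma$ is discrete, Zariski dense, and not a lattice. We also assume $\psi_\Gamma\not\leq\rho$, since otherwise $\mu_\Gamma=0$ and both theorems hold.

\subsection{The growth indicator function}\label{ss:gif}
We use the following facts from \cite{Ben97,Qui02}. The function $\psi_\Gamma$ is homogeneous, concave, upper semicontinuous, $\iota$-invariant, and unchanged when $\Gamma$ is conjugated. It is non-negative on the limit cone, which has non-empty interior. Moreover $\delta_\Gamma=\max_{\|v\|=1}\psi_\Gamma(v)$. If a linear form $\phi$ satisfies $\phi>\psi_\Gamma$ on $\fa_+\setminus\{0\}$, then
\begin{equation}\label{eq:series}
\sum_{\gamma\in\Gamma}e^{-\phi(\mu_+(\gamma))}<\infty .
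\end{equation}
By concavity and semicontinuity, $\psi_\Gamma$ is the infimum of these forms on $\fa_+$.

\subsection{The critical functional}\label{ss:mu}
We need two properties of $\mu_\Gamma$. The first is \cite[Theorem~1.5 and Section~3]{Wol25}, and the second then follows from \cite[Theorem~1.1]{LWW}.

\begin{theorem}\label{thm:wolf}
We have $\mu_\Gamma=(c_1,\dots,c_k,0,\dots,0,-c_k,\dots,-c_1)$ with $1\leq k\leq n/2$ and $c_1\geq\dots\geq c_k>0$, and the following hold.
\begin{enumerate}
\item $\psi_\Gamma\leq\rho+\mu_\Gamma$, with equality at the vector $(1,\dots,1,0,\dots,0,-1,\dots,-1)$ having $k$ entries of each sign.
\item For every $\eta>0$ there is $C_\eta$ such that for $v\in\fa_+$ and $f_1,f_2\in L^2(\Gamma\bk G)^K$,
\[
|\langle e^vf_1,f_2\rangle|\leq C_\eta\, e^{(\mu_\Gamma-\rho)(v)+\eta\|v\|}\|f_1\|\|f_2\| .
\]
\end{enumerate}
\end{theorem}

\subsection{Products of regular elements}
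Let $N_r^\pm$ be the exponential of the closed ball of radius $r$ in the Lie algebra of $N^\pm$, and put $G_r(z)=N_r^-Me^zN_r^+$. We call $z$ \emph{$C$-regular} if $z_i-z_{i+1}\geq C$ for all $i$. The following ping-pong facts are standard.

\begin{lemma}\label{lem:prod}
For every small $r>0$ there are $C$ and an identity neighborhood $U\subset G$ such that the following hold for $C$-regular $z,z_1,\dots,z_k$.
\begin{enumerate}
\item $UMe^zU\subset G_r(z+O(1))$.
\item $G_r(z)$ maps $N^-_{2r}P^+$ into itself, and $G_r(z_1)\cdots G_r(z_k)\subset G_{2r}(\sum z_l+O(k))$.
\item If $g,g'\in G_r(z+O(1))$ and $gN_{2r}^-P^+$ meets $g'N_{2r}^-P^+$, then $g^{-1}g'$ lies in a compact set independent of $z$.
\end{enumerate}
The same holds for the inverses, with the signs $\pm$ exchanged.
\end{lemma}

\begin{proof}
Near the identity, $G$ factors smoothly as $N^-AN^+$. Conjugation by $e^z$ contracts $N^-$, and conjugation by $e^{-z}$ contracts $N^+$. For (i) and (ii), refactor each product in $N^+N^-$ and move the unipotent parts outwards. The resulting changes of the outermost factors are bounded by a geometric series. For (iii), let $\bar n,\bar n'$ be the $N^-$-parts of $g,g'$. The hypothesis says that $e^{-z}\bar n^{-1}\bar n'e^z$ is bounded, so $g^{-1}g'$ is bounded.
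\end{proof}

\section{Partial dimensions}\label{sec:walk}

\subsection{Crossings}
Let $u$ be in the interior of $\fa_+$. For $x\in\fa$, picture $n$ particles on a line, with particle $i$ at position $x_i+tu_i$ at time $t$. If $i<j$, then $i$ overtakes $j$ at time
\[
t_{ij}=-\frac{x_i-x_j}{u_i-u_j}.
\]
We say that the pair $\{i,j\}$ \emph{crosses} at that time. The times $t_a\coloneqq t_{a,a+1}$ can be prescribed freely, and $t_{ij}$ is a weighted average of $t_i,\dots,t_{j-1}$. We call $x$ \emph{simple} if all crossing times are distinct. The connected components of the set of simple $x$ are called \emph{cells}. They are open convex cones, invariant under translation by $\R u$.

This section and the next prove the following proposition. Section~\ref{sec:proofs} uses nothing else from them.

\begin{proposition}\label{prop:dims}
Let $v$ be in the interior of $\fa_+$ with $\psi_\Gamma(v)>0$, and let $\varepsilon>0$. There are $u$ in the interior of $\fa_+$ with $\|u-v\|<\varepsilon$, numbers $h_\pm\in[\psi_\Gamma(v)-\varepsilon,\psi_\Gamma(u)]$, and numbers $d_{ij}(x)\in[0,1]$, defined for simple $x$ and $i\neq j$, with the following properties.
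\begin{enumerate}[label={\rm(D\arabic*)}]
\item $d_{ij}(x)$ depends on $x$ only through the set of pairs that cross before $\{i,j\}$.
\item $\sum_{i<j}d_{ij}(x)(u_i-u_j)=h_+$ and $\sum_{i<j}d_{ji}(x)(u_i-u_j)=h_-$.
\item If $\{a,a+1\}$ crosses first, then $d_{a,a+1}(x)>0$. If it crosses last, then $d_{a+1,a}(x)>0$.
\item If $i,j,k$ are distinct and $d_{ij}(x),d_{jk}(x)>0$, then $d_{ik}(x)\geq1-\varepsilon$.
\item $\sum_{i\neq j}d_{ij}(x)|z_i-z_j|\leq2(\rho+\mu_\Gamma)(z^+)$ for all $z\in\fa$.
\end{enumerate}
\end{proposition}

\subsection{A random walk of nearly maximal entropy}
Let $\omega=(\gamma_l)_{l\in\Z}$ be independent, identically distributed elements of $\Gamma$ whose law has finite support generating a Zariski dense subgroup. We refer to \cite{BQ} for the basic theory. Let $u$ be the Lyapunov vector. Let $\xi^+$ and $\xi^-$ be the limit flags of $\gamma_1\gamma_2\cdots$ and $\gamma_0^{-1}\gamma_{-1}^{-1}\cdots$. They are independent. The Furstenberg entropies of the walk and of its inverse are the mutual information $h_+$ between $\gamma_1$ and $\xi^+$, and the mutual information $h_-$ between $\gamma_0$ and $\xi^-$.

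The next construction follows ideas of \cite{Ben97,Qui02}.

\begin{lemma}\label{lem:walk}
Let $v$ be as in Proposition~\ref{prop:dims} and $\eta>0$. After conjugating $\Gamma$, there are such a walk and $s>0$ with
\[
\|u/s-v\|<\eta,\qquad h_\pm/s>\psi_\Gamma(v)-\eta,
\]
for which $(\xi^+,\xi^-)$ stays in a compact set of transverse pairs.
\end{lemma}

\begin{proof}
By the definition of $\psi_\Gamma$, there are arbitrarily large $s$ and vectors $z$ with $\|z/s-v\|<\eta/2$ such that at least $e^{s(\psi_\Gamma(v)-\eta/2)}$ elements $\gamma\in\Gamma$ satisfy $\|\mu_+(\gamma)-z\|\leq1$. Write them as $k_1e^{\mu_+(\gamma)}k_2$ with $k_1,k_2\in K$.

For each $(k_1^0,k_2^0)\in K^2$, Zariski density gives $\varphi\in\Gamma$ and $n_0\in N^+$ with $k_2^0\varphi k_1^0\in N^-MAn_0$. Put $c=k_1^0n_0^{-1}$. If $(k_1,k_2)$ is close to $(k_1^0,k_2^0)$ and $s$ is large, then $c^{-1}\gamma\varphi c\in G_{r/4}(z+O(1))$ by Lemma~\ref{lem:prod}(i). Cover $K^2$ by finitely many such neighborhoods and keep the most popular one. After conjugating $\Gamma$ we obtain
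\[
S\subset\Gamma\cap G_{r/4}(z+O(1)),\qquad\log\#S\geq s(\psi_\Gamma(v)-\eta/2)-O(1).
\]
By Lemma~\ref{lem:prod}(iii) and discreteness, we may pass to a fixed proportion of $S$ so that the sets $\gamma N_{2r}^-P^+$, $\gamma\in S$, are disjoint, and so are the sets $\gamma^{-1}N_{2r}^+P^-$.

Fix $\beta\in S$. For every $\gamma\in\Gamma$ in a non-empty Zariski open set and all large $l$, the element $\beta^l\gamma\beta^l$ lies in $G_r(z')$ for some $C$-regular $z'$. So we can add finitely many such elements to $S$ and generate a Zariski dense subgroup. Give them a very small total mass, and spread the remaining mass uniformly over $S$.

By Lemma~\ref{lem:prod}(ii), $u=z+O(1)$, and $\xi^+$ and $\xi^-$ stay near the standard pair of opposite flags. On the event $\gamma_1\in S$, the flag $\xi^+$ determines $\gamma_1$. Fano's inequality therefore gives $h_+\geq\log\#S-1$, and likewise for $h_-$.
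\end{proof}

Fix such a walk. The flags $\xi^\pm$ split $\R^n$ into lines $L_i=\xi_i^+\cap\xi^-_{n+1-i}$. Choose $g(\omega)$ measurably in a compact subset of $G$ so that its $i$-th column spans $L_i$. If $\sigma$ is the shift, then
\begin{equation}\label{eq:cocycle}
\Gamma g(\sigma^k\omega)M=\Gamma g(\omega)e^{S_k(\omega)}M\qquad(k\in\Z),
\end{equation}
where $S_k$ is an $\fa$-valued additive cocycle with bounded increments and mean $u$.

\subsection{The theorem of Ledrappier and Lessa}
Let $x$ be simple and $i\neq j$. List the particles at the time when $\{i,j\}$ crosses, in order of decreasing position, putting $j$ just before $i$. Adding up the lines $L_a$ in this order gives a full flag $\zeta$. The position of $L_i$ in the two-dimensional subquotient of $\zeta$ spanned by $L_j$ and $L_i$ is a point of a projective line. Let $\mathcal F_{ij}$ be the $\sigma$-algebra generated by $(\zeta,\xi^-)$ if $i<j$, and by $(\zeta,\xi^+)$ if $i>j$.

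\begin{theorem}[{\cite[Theorem~1.6]{LL}}]\label{thm:LL}
The conditional law of this point given $\mathcal F_{ij}$ is almost surely exact dimensional, with a non-random dimension $d_{ij}(x)\in[0,1]$. These numbers satisfy {\rm(D2)}.
\end{theorem}

We explain the translation from \cite{LL}. At a time with no crossing, consider the admissible topology on $\{1,\dots,n\}$ in which the atom of $a$ consists of $a$ and those $b>a$ that $a$ has not yet overtaken. Its configuration consists of $\xi^-$ and the flag given by the current order of the particles. When $i$ overtakes $j$, the topology becomes one step finer. The cited theorem says that the conditional measures on the fibers are exact dimensional, with dimension equal to the increment of the entropy $\kappa_T$ divided by $u_i-u_j$. This entropy starts at $0$ and ends at $h_+$. The case $i>j$ is the same statement for the inverse walk.

Property (D1) holds by definition. If $\{a,a+1\}$ crosses first, then $\mathcal F_{a,a+1}$ is generated by $\xi^-$ alone. Confining the point to an interval of length $\delta$ then confines $\xi_a^+$ to the $O(\delta)$-neighborhood of a hyperplane in $\mathbb P(\Lambda^a\R^n)$. By Zariski density and Guivarc'h's regularity theorem \cite[Theorem~14.1]{BQ}, this has probability $O(\delta^\kappa)$ for some $\kappa>0$. So $d_{a,a+1}(x)>0$. The inverse walk gives the other half of (D3).

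\section{High entropy at infinity}\label{sec:entropy}

We keep the walk and fix a cell. Its partial dimensions are written $d_{ij}$.

\begin{proposition}\label{prop:D}
There are numbers $D_{ij}\in[d_{ij},1]$, $i\neq j$, such that:
\begin{enumerate}
\item if $i,j,k$ are distinct and $d_{ij},d_{jk}>0$, then $D_{ik}=1$;
\item $\sum_{i<j}D_{ij}(u_i-u_j)$ and $\sum_{i<j}D_{ji}(u_i-u_j)$ are at most $\psi_\Gamma(u)$;
\item $\sum_{i\neq j}D_{ij}|z_i-z_j|\leq2(\rho+\mu_\Gamma)(z^+)$ for all $z\in\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:dims} from Proposition~\ref{prop:D}]
Use the walk of Lemma~\ref{lem:walk} and divide $u$ and $h_\pm$ by $s$. We already have (D1)--(D3). Part (iii) gives (D5), and (ii) gives $h_\pm\leq\psi_\Gamma(u)$. By (ii) and (D2),
\[
0\leq(D_{ij}-d_{ij})|u_i-u_j|\leq\psi_\Gamma(u)-\min(h_+,h_-).
\]
The right side tends to $0$ with $\eta$, because $\psi_\Gamma$ is upper semicontinuous. So (i) gives (D4) for small $\eta$.
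\end{proof}

\subsection{Boxes and information}
An \emph{array} is a family $f=(f_{ij})$ of real numbers with $f_{ii}=0$ and $f_{ik}\leq f_{ij}+f_{jk}$ for all $i,j,k$. Arrays are ordered entrywise, and the maximum $f\vee f'$ of two arrays is an array. For $z\in\fa$ let $f+z$ be the array $(f_{ij}+z_i-z_j)$. Adding $t$ to the single entry $f_{ij}$ gives $f+t\one_{ij}$, which may or may not be an array. Put
\[
\|X\|_f=\max_{i,j}e^{f_{ij}}|X_{ji}|,\qquad B_r(f)=\{g\in G\colon\|g-1\|_f\leq r\},\qquad B(f)=B_{r_0}(f).
\]
Here $r_0$ is a small constant with $B(0)^{\pm1}\subset U$. Note that $B_r(f+z)=e^zB_r(f)e^{-z}$.

The inequalities defining an array give $\|XY\|_f\leq n\|X\|_f\|Y\|_f$ and, by the cofactor formula, $\|g^{-1}\|_f\leq n!\,\|g\|_f^{n-1}$. So, uniformly in $f$, products and inverses of boxes $B_r(f)$ lie in boxes of bounded radius, each $B_r(f)$ is covered by $O_{r,r'}(1)$ left translates of $B_{r'}(f)$, and $|B_r(f)|\asymp_r e^{-\sum f_{ij}}$.

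Let $f\leq f'$. A partition $\cP$ of $B(f)$ is \emph{adapted to $f'$} if the atom $\cP(b)$ of each $b$ lies in $bB_C(f')$, and each left translate of $B(f')$ meets at most $C$ atoms. The constant $C$ will depend only on $n$. Such a partition has $O(e^{\sum(f'_{ij}-f_{ij})})$ atoms. Maximal separated sets provide adapted partitions, even with $\cP(b)\subset bB(f')$.

Let $y=\Gamma g$ be a random point of a compact subset of $\Gamma\bk G$, and let $\tilde m$ be the sum of all left $\Gamma$-translates of the law of $g$. We define the random variable
\[
I(f)=-\log\tilde m(gB(f)).
\]
For random variables, $\approx$ means that the difference is bounded in $L^1$ by a constant independent of the arrays and of the law of $y$.

\begin{lemma}\label{lem:local}
For fixed $r\geq r_0$ we have $-\log\tilde m(gB_r(f))\approx I(f)$. Let $b$ be uniform in $B(f)$ and independent of $y$, and put $g'=gb^{-1}$, $y'=\Gamma g'$. If $\cP$ is adapted to $f'$, then
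\[
-\log\tilde m(g'\cP(b))\approx I(f'),\qquad-\log\Prob(\cP(b)\mid y')\approx I(f')-I(f).
\]
\end{lemma}

\begin{proof}
By unfolding, $y'$ has density $\tilde m(g'B(f))/|B(f)|$ on $\Gamma\bk G$, and
\[
\Prob(b\in F\mid y')=\tilde m(g'F)/\tilde m(g'B(f))\quad\text{for }F\subset B(f).
\]
Also $\int_{\Gamma\bk G}\tilde m(g'F)\,dy'=|F|$ for every $F\subset G$. Hence
\[
\E\,\frac{\tilde m(gB_r(f'))}{\tilde m(g'\cP(b))}\leq\frac1{|B(f)|}\sum_{F\in\cP}|FB_r(f')|=O_r(1).
\]
A partition with $\cP(b)\subset bB(f')$ now gives the first claim. For a general adapted partition and $r=C$ the ratio is at least $1$, which gives the second claim. The third follows by applying the second to $\cP$ and to the trivial partition.
\end{proof}

\subsection{Pushing to infinity}
Choose concentric closed balls $\mathcal D\subsetneq\mathcal D'$ inside the cell. By the ergodic theorem we can choose $\eta_R\to0$ and $R'=R'(R)$ with $R'/R\to\infty$, as the integer $R$ tends to infinity, so that the event
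\[
\Omega_R=\{\|S_k-ku\|\leq\eta_RR\text{ for all }|k|\leq2R'\}
\]
has probability tending to $1$. Let $\omega$ be conditioned on $\Omega_R$, let $x$ be independent of $\omega$ and uniform in $\mathcal D_R=R\mathcal D+[0,R']u$, and put
\[
y_R=\Gamma g(\omega)e^x .
\]
By \eqref{eq:cocycle}, $y_R$ stays within distance $O(R)$ of the base point. For fixed $z\in\fa$, the laws of $y_R$ and $y_Re^z$ differ by $o(1)$ in total variation, and by $O_z(1/R')$ if $z\in\R u$.

Let $I_R$ be the information function of $y_R$. Along a fixed non-principal ultrafilter, define
\[
\Phi(f)=\lim_R\E\,[I_R(f)-I_R(0)].
\]
By Lemma~\ref{lem:local}, for $f\leq f'$ the mean of $I_R(f')-I_R(f)$ is the conditional Shannon entropy $H(\cP(b)\mid y')$, up to $O(1)$. So $\Phi$ is finite, and for $f\leq f'$ and $f\leq f''$ we have
\begin{gather}
0\leq\Phi(f')-\Phi(f)\leq\textstyle\sum(f'_{ij}-f_{ij})+O(1),\label{eq:lip}\\
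\Phi(f'\vee f'')-\Phi(f'')\leq\Phi(f')-\Phi(f)+O(1),\label{eq:sub}\\
\Phi(f'+z)-\Phi(f+z)=\Phi(f')-\Phi(f)+O(1),\label{eq:trans}
\end{gather}
with constants depending only on $n$. Here \eqref{eq:sub} is subadditivity of entropy. For \eqref{eq:trans}, translating the arrays by $z$ amounts to replacing $y_R$ by $y_Re^z$, and the conditional entropy of a fixed finite partition is uniformly continuous in total variation.

The next lemma is in the spirit of Milnor's directional entropy \cite{Mil}.

\begin{lemma}\label{lem:linear}
There are $D_{ij}\in[0,1]$ such that for every array $f$,
\[
\Phi(Tf)=T\sum_{i\neq j}D_{ij}f_{ij}+o(T)\qquad(T\to\infty).
\]
\end{lemma}

\begin{proof}
Fix $i\neq j$. For $t>0$ let $\varphi(t)$ be the infimum of $\Phi(f+t\one_{ij})-\Phi(f)$ over all $f$ such that $f$ and $f+t\one_{ij}$ are arrays. Arrays form a convex set, so $\varphi$ is superadditive. By \eqref{eq:lip}, $D_{ij}\coloneqq\lim_{t\to\infty}\varphi(t)/t$ lies in $[0,1]$.

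Call $f$ \emph{strict} if $f_{ac}<f_{ab}+f_{bc}$ whenever $b\notin\{a,c\}$. For strict $f$, the numbers $w_a=\frac12(f_{aj}-f_{ia})$ satisfy $w_i-w_j=f_{ij}$, and $w_a-w_b<f_{ab}$ for all other pairs $a\neq b$. Fix $t$ and an array $f^0$ attaining $\varphi(t)$ up to $1$. It follows that for large $T$ there is $z\in\fa$ with $f^0+z\leq Tf$ and with equality in the entry $(i,j)$. By \eqref{eq:sub} and \eqref{eq:trans},
\[
\varphi(t)\leq\Phi(Tf+t\one_{ij})-\Phi(Tf)\leq\varphi(t)+O(1),
\]
uniformly for $f$ in a compact set of strict arrays.

Strict arrays form an open convex set, so any two of them are joined inside it by a polygonal path parallel to the axes. Sum the last estimate along such a path, and let first $T$ and then $t$ tend to infinity. This gives
\[
\Phi(Tf')-\Phi(Tf)=T\sum D_{ij}(f'_{ij}-f_{ij})+o(T)
\]
for strict $f,f'$. Every array, including $0$, becomes strict when a small positive constant is added to its off-diagonal entries. So \eqref{eq:lip} and $\Phi(0)=0$ finish the proof.
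\end{proof}

\subsection{The lower bound}
The next lemma gives $D_{ij}\geq d_{ij}$, because $I_R(f')\geq I_R(f)$ for $f'\geq f$. We will also need its uniformity in $f$.

\begin{lemma}\label{lem:lower}
Let $\eta>0$. For all sufficiently large $t$ and all arrays $f$ and $f'=f+t\one_{ij}$,
\[
\limsup_{R\to\infty}\ \Prob\big[I_R(f')-I_R(f)<(d_{ij}-\eta)t\big]<\eta .
\]
\end{lemma}

\begin{proof}
The constants in this proof do not depend on $f$, $t$, or $R$, and $R$ is large in terms of $f$ and $t$. Let $b$, $y'$, and $\cP$ be as in Lemma~\ref{lem:local}. Let $\mathcal A(y')$ be the union of the atoms whose conditional probability given $y'$ is at least $e^{-(d_{ij}-\eta/2)t}$. There are at most $e^{(d_{ij}-\eta/2)t}$ of them. By Lemma~\ref{lem:local} and Markov's inequality, it suffices to show that $\Prob[b\in\mathcal A(y')]$ is small for large $t$.

We first shift time to the crossing of $\{i,j\}$. The increments of $S_k$ are bounded, so there is $|k|\leq2R'$ such that $x'=x-S_k(\omega)$ lies in
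\[
\Sigma_R=\{x'\in R\mathcal D'+\R u\colon|x'_i-x'_j+f_{ij}|\leq C\}.
\]
Each map $(\omega,x)\mapsto(\sigma^k\omega,x-S_k(\omega))$ preserves the product of the unconditioned law of $\omega$ with Lebesgue measure. Moreover $R'\operatorname{vol}\Sigma_R\asymp\operatorname{vol}\mathcal D_R$. By \eqref{eq:cocycle}, the law of $y_R$ is thus at most a constant times the law of
\[
y=\Gamma g(\omega)e^{x'}m,
\]
where $\omega$ is unconditioned, $x'\in\Sigma_R$ and $m\in M$ are uniform, and the three are independent. It is enough to estimate $\Prob[b\in\mathcal A(yb^{-1})]$ for this $y$.

Choose an $\mathcal F_{ij}$-measurable $g_*$ in a compact set whose columns, in the order defining $\zeta$, also span the flag $\zeta$. Then
\[
g(\omega)=g_*(1+\tau E_{ji})p,
\]
where $\tau\in\R$ and $p$ are bounded, $p$ is triangular for that order, and $p_{ji}=0$. Given $\mathcal F_{ij}$, the coordinate $\tau$ has exact dimension $d_{ij}$ by Theorem~\ref{thm:LL}.

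Apart from the pair $\{i,j\}$, the coordinates of $x'$ are in the same order and differ by $\gg R$. So the off-diagonal entries of $e^{-x'}pe^{x'}$ are exponentially small in $R$. With $y_*=\Gamma g_*e^{x'}$ we get
\[
y=y_*c,\qquad c\in(1+\tau e^{x'_i-x'_j}E_{ji})B_C(f'),\qquad e^{x'_i-x'_j}\asymp e^{-f_{ij}} .
\]
Put $b_*=bc^{-1}$, so that $yb^{-1}=y_*b_*^{-1}$. Given $(\omega,x',m)$, the law of $b_*$ is at most a constant times the uniform law on a box $B_{C'}(f)$. At the cost of that constant we may take $b_*$ uniform in this box and independent of the rest.

Now condition on $\mathcal F_{ij}$, $x'$, and $b_*$. This fixes $\mathcal A(y_*b_*^{-1})$. The condition that $b_*c$ lies in a given atom confines $\tau$ to an interval of length $O(e^{-t})$. By exact dimensionality, the largest possible conditional mass of $e^{(d_{ij}-\eta/2)t}$ such intervals tends to $0$ almost surely as $t\to\infty$. Dominated convergence completes the proof.
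\end{proof}

\subsection{Commutators}

\begin{proof}[Proof of Proposition~\ref{prop:D}(i)]
Let $f$ be the array with $f_{ij}=f_{jk}=5$ and all other off-diagonal entries equal to $10$. Let $T=\ell\log2$ with $\ell$ a large integer. For each $\ell$ we choose $R$ so far along the ultrafilter that the finitely many limiting estimates used below hold. Take $b\in B(Tf)$ and $y'$ as in Lemma~\ref{lem:local}. All laws and entropies below are conditional on $y'$, and all estimates are averaged over $y'$. For a real number $X$, let $X^{(s)}$ be $X$ rounded down to a multiple of $2^{-s}$.

\emph{Step 1: points and lines.} Put
\[
X=e^{5T}\frac{b_{ji}}{b_{ii}},\quad Y=e^{5T}\frac{b_{kj}}{b_{jj}},\quad Z=e^{10T}\frac{b_{ki}}{b_{ii}},\quad V=Z-XY.
\]
These variables are bounded by $O(r_0)$. Matrix multiplication shows that
\[
b\in(1+e^{-5T}XE_{ji}+e^{-5T}YE_{kj}+e^{-10T}ZE_{ki})\,B_C\big(T(f+\one_{ij}+\one_{jk}+\one_{ik})\big).
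\]
For two unipotent factors of this form, the inverse of the first times the second has coordinates $X'-X$, $Y'-Y$, and
\[
Z'-Z-Y(X'-X)=V'-V+X'(Y'-Y).
\]
Consequently, for $0\leq s\leq\ell$, the variables $X^{(s)}$ and $Y^{(s)}$ define partitions adapted to $Tf+s\log2\,\one_{ij}$ and $Tf+s\log2\,\one_{jk}$. The \emph{point} $\pi=(X^{(\ell)},Z^{(\ell)})$ defines a partition adapted to $T(f+\one_{ij}+\one_{ik})$, and the \emph{line} $\lambda=(Y^{(\ell)},V^{(\ell)})$ one adapted to $T(f+\one_{jk}+\one_{ik})$. By Lemmas~\ref{lem:local} and \ref{lem:linear}, up to $o(T)$,
\begin{equation}\label{eq:ents}
\begin{gathered}
H(X^{(\ell)})=H(\pi\mid\lambda)=D_{ij}T,\qquad H(Y^{(\ell)})=H(\lambda\mid\pi)=D_{jk}T,\\
H(Z^{(\ell)}\mid X^{(\ell)})=D_{ik}T .
\end{gathered}
\end{equation}

Let $\nu_X$ and $\nu_Y$ be the laws of $X^{(\ell)}$ and $Y^{(\ell)}$. Fix $\eta>0$. Call a dyadic interval of length $2^{-s}$ \emph{good} if none of its dyadic subintervals of length $2^{-s-m}$ carries more than a tenth of its $\nu_X$-mass. Since $d_{ij}>0$, Lemmas~\ref{lem:local} and \ref{lem:lower} provide an integer $m$, independent of $\ell$, such that for every $s\leq\ell-m$ the interval of length $2^{-s}$ containing $X$ is good with probability at least $1-\eta$.

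\emph{Step 2: a chain.} Fix $N=4^L$, with $L$ large in terms of $m$. From now on $o(\cdot)$ refers to $\ell\to\infty$ with $\eta$ and $N$ fixed. Let $\pi_0,\lambda_1,\pi_1,\dots,\lambda_N,\pi_N$ be the Markov chain in which every adjacent point and line have the joint law of $(\pi,\lambda)$. Write $\pi_l=(X_l,Z_l)$ and $\lambda_l=(Y_l,V_l)$. Then
\begin{equation}\label{eq:chain}
Z_N=Z_0-Y_1X_0+Y_NX_N+\sum_{l=1}^{N-1}(Y_l-Y_{l+1})X_l+O(N2^{-\ell}).
\end{equation}
Given $\pi_0$, the chain is determined up to $O_N(1)$ choices by $(X_l,Y_l)_{l=1}^N$. By \eqref{eq:ents}, these variables therefore have conditional entropy $N(D_{ij}+D_{jk})T+o(T)$ given $\pi_0$. Equivalently, their conditional law has mean relative entropy $o(\ell)$ with respect to $(\nu_X\otimes\nu_Y)^{\otimes N}$.

We claim that $|Y_l-Y_{l+1}|\geq2^{-\eta\ell}$ for all $l<N$ with probability $1-o(1)$. Call a dyadic interval of length $2^{-\lfloor\eta\ell\rfloor}$ \emph{light} if its $\nu_Y$-mass is at most $2^{-d_{jk}\eta\ell/2}$. By Lemmas~\ref{lem:local} and \ref{lem:lower}, all $Y_l$ lie in light intervals with probability $1-o(1)$. Under the product measure, the event that $Y_l$ and $Y_{l+1}$ lie in equal or adjacent light intervals has probability at most $3\cdot2^{-d_{jk}\eta\ell/2}$. Since $d_{jk}>0$ and the relative entropy is $o(\ell)$, this event has probability $o(1)$ for the chain. This proves the claim.

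\emph{Step 3: summing over scales.} Let $\mathcal G$ be generated by $y',\pi_0,X_N,Y_1,\dots,Y_N$. We work on the $\mathcal G$-measurable event of the claim, and choose integers $0\leq k_l\leq\eta\ell$ with $|Y_l-Y_{l+1}|\asymp2^{-k_l}$. For $\eta\ell\leq s\leq\ell$ put
\[
\mathbf X_s=(X_l^{(s-k_l)})_{1\leq l<N}.
\]
The relative entropy of the law of $\mathbf X_s$ given $\mathcal G$, with respect to its law under $\nu_X^{\otimes(N-1)}$, increases with $s$ and has mean $o(\ell)$. Put $m'=m+2L$, and choose $s$ uniformly between $\eta\ell$ and $\ell-m'$. By the chain rule and Pinsker's inequality, the law of $\mathbf X_{s+m'}$ given $(\mathcal G,\mathbf X_s)$ is on average within $o(1)$, in total variation, of the corresponding product law. Under this product law the $X_l$ are independent, and each is distributed as $\nu_X$ conditioned on its interval of length $2^{-(s-k_l)}$. Each $X_l$ has marginal law $\nu_X$, so by Step~1 at least half of these intervals are good with probability $1-O(\eta)$.

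Suppose that this is so. By \eqref{eq:chain}, $\mathcal G$ and $\mathbf X_{s+m'}$ determine $2^sZ_N$ up to $O(1)$. Under the product law, $2^sZ_N$ is, up to a constant and this error, a sum of $N-1$ independent variables. Each ranges over an interval of bounded length, and at least half have variance $\gg4^{-m}$. By the Berry--Esseen theorem, the sum gives mass $O_m(2^{-L})$ to every unit interval. So its entropy at scale $1$ is at least $L\log2-O_m(1)$. Its variance is $O(4^L)$, so its entropy at scale $2^L$ is $O(1)$.

Conditioning does not increase entropy. Hence, on average over $s$,
\[
H(Z_N^{(s)}\mid Z_N^{(s-L)},\mathcal G)\geq(1-O(\eta))L\log2-O_m(1)-o(1).
\]
The sum of the left side over $s$ is at most $L\,H(Z_N\mid\mathcal G)\leq L\,H(Z_N\mid X_N)$. By \eqref{eq:ents} we obtain $D_{ik}\geq1-O(\eta)-O_m(1)/L$. Let $L\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{The upper bounds}

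\begin{proof}[Proof of Proposition~\ref{prop:D}(ii) and (iii)]
Let $z\in\fa$, $a=e^{Tz}$, and $B=B(0)$. Put $Q=BaB^{-1}$ and
\[
(\mathcal LF)(y)=\int_QF(yw)\,dw.
\]
Let $f^z$ be the array $\max(0,z_i-z_j)$. Take $b_0,b_1$ uniform in $B$, independent of each other and of $y_R=\Gamma g$, and put
\[
y_0=y_Rb_0^{-1},\qquad w=b_0ab_1^{-1}\in Q,\qquad y_1=y_0w=y_Rab_1^{-1}.
\]
Let $p_0$, $p_1$, and $p$ be the densities of $y_0$, $y_1$, and $(y_0,w)$. As in Lemma~\ref{lem:local},
\[
p(y_0,w)=|B|^{-2}\,\tilde m\big(gb_0^{-1}B\cap gab_1^{-1}Ba^{-1}\big)\leq|B|^{-2}\,\tilde m\big(gB_C(Tf^z)\big).
\]
By that lemma, up to $O(1)$,
\[
-\E\log p\geq\E I_R(Tf^z),\quad-\E\log p_0=\E I_R(0),\quad-\E\log p_1=\E I_R(0+Tz).
\]
We apply Jensen's inequality $\E\log(\chi/p)\leq\log\int\chi$ to two functions $\chi(y_0,w)\geq0$.

For (iii), take $\chi=\sqrt{p_0(y_0)p_1(y_0w)}\,\one_Q(w)$. Then $\int\chi$ is at most the norm of $\mathcal L$ on $L^2(\Gamma\bk G)$. Replacing $Q$ by $KQK$ can only increase this norm, and $|KQK|=O(e^{2T\rho(z^+)})$. So Theorem~\ref{thm:wolf}(ii) bounds it by $e^{T(\rho+\mu_\Gamma)(z^+)+o(T)}$. Therefore
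\[
2\Phi(Tf^z)-\Phi(0+Tz)\leq2T(\rho+\mu_\Gamma)(z^+)+o(T),
\]
and Lemma~\ref{lem:linear} gives (iii).

For (ii), let $z=u$, let $T$ be large, and let $\phi$ be as in \eqref{eq:series}. By Lemma~\ref{lem:prod}(i) and (ii), the Cartan projections of the elements of $Q^k$ lie within $O(k)$ of $kTu$. By Lemma~\ref{lem:prod}(iii), a product in $Q^k$ determines its first factor up to a set of bounded volume. So the $k$-fold convolution of $\one_Q$ is at most $C^k$. These constants do not depend on $T$.

Let $\mathcal K_R\subset\Gamma\bk G$ be a ball of radius $O(R)$ about the base point that contains $y_0$ and $y_1$. On $\mathcal K_R$ we have, by \eqref{eq:series},
\begin{align*}
\mathcal L^k\one_{\mathcal K_R}&\leq C^ke^{O(R)}\,\#\{\gamma\in\Gamma\colon\|\mu_+(\gamma)-kTu\|\leq O(k+R)\}\\
&\leq e^{kT\phi(u)+O_\phi(k+R)}.
\end{align*}
Hence for a suitable $\Lambda=T\phi(u)+O_\phi(1)$, the function $F=\sum_{k\geq0}e^{-k\Lambda}\mathcal L^k\one_{\mathcal K_R}$ satisfies $\mathcal LF\leq e^\Lambda F$, and $0\leq\log F\leq O_\phi(R)$ on $\mathcal K_R$. Taking $\chi=p_0(y_0)\one_Q(w)F(y_0w)/F(y_0)$ gives
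\[
\E[I_R(Tf^u)-I_R(0)]\leq\Lambda+O(1)+\E\log F(y_0)-\E\log F(y_1).
\]
The laws of $y_0$ and $y_1$ differ by $O(T/R')$ in total variation. So the last difference is $O_\phi(TR/R')$, which tends to $0$ as $R\to\infty$. Thus $\Phi(Tf^u)\leq T\phi(u)+O_\phi(1)$, and
\[
\sum_{i<j}D_{ij}(u_i-u_j)\leq\phi(u).
\]
Take the infimum over $\phi$. The second sum is bounded in the same way with $z=-u$: this replaces $Q$ by $Q^{-1}$, and we count the inverses of the same elements of $\Gamma$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Call $v\in\fa_+$ \emph{generic} if the differences $v_i-v_j$, $i<j$, are positive and distinct, and the ratios $(v_1-v_a)/(v_b-v_n)$, $1<a,b<n$, are distinct. This is an open, dense, $\iota$-invariant condition. The limit cone has non-empty interior and $\psi_\Gamma$ is concave. So every point of the limit cone can be moved slightly to a generic point while decreasing $\psi_\Gamma$ as little as we like.

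We apply Proposition~\ref{prop:dims} to a generic $v$ with $\psi_\Gamma(v)>0$, always with $\varepsilon$ small in terms of $v$. In particular $u$ is generic. In a given cell, write $i\to j$ if $i=j$ or $d_{ij}>0$. By (D4) this relation is transitive. Call $i$ and $j$ \emph{equivalent} if $i\to j$ and $j\to i$. By (D3), each of the relations $a\to a+1$ and $a+1\to a$ holds in some cell.

\subsection{Passing between cells}
Any two cells are connected by a sequence of cells in which consecutive ones share a wall. The linear form $t_{ij}-t_{kl}$ in $x$ involves three or four coordinates. In the first case its vanishing means that three particles meet. In the second case it is not proportional to the form of any other two pairs, because the differences of the $u_a$ are distinct. By (D1), passing through a wall can therefore change $d_{ij}$ and $d_{ji}$ only for the following \emph{affected pairs} $\{i,j\}$: either the three pairs in a triple, or two disjoint pairs.

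\begin{lemma}\label{lem:classes}
In every cell, each equivalence class has at most two elements.
\end{lemma}

\begin{proof}
Suppose that $J$ consists of three equivalent indices in some cell, and pass through a wall. If at most one pair in $J$ is affected, the elements of $J$ remain equivalent by transitivity. Otherwise the affected pairs are exactly those in $J$. By (D4), all six numbers $d_{ij}$ with $i,j\in J$ were at least $1-\varepsilon$. The two sums in (D2) do not change, so all six remain positive. Hence the elements of $J$ are equivalent in every cell.

For $k\notin J$, at most two of the three pairs $\{j,k\}$, $j\in J$, are affected at any wall. So the sets $\{k\colon J\to k\}$ and $\{k\colon k\to J\}$ do not depend on the cell. By (D3), each of them contains the neighbors $a\pm1$ in $\{1,\dots,n\}$ of each of its elements $a$. Thus all indices are equivalent. Now (D4) and (D2) give $\psi_\Gamma(u)\geq h_+\geq(1-\varepsilon)2\rho(u)$, which contradicts \eqref{eq:gap}.
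\end{proof}

\subsection{The direction of the critical functional}

\begin{proposition}\label{prop:rankone}
In Theorem~\ref{thm:wolf} we have $k=1$. Thus $\mu_\Gamma=c_1\vartheta$ and $\psi_\Gamma(\vartheta)=\rho(\vartheta)+2c_1$.
\end{proposition}

\begin{proof}
Suppose that $k\geq2$, and let $s_m=c_1+\dots+c_m$ for $0\leq m\leq k$. In a given cell put $e_{ij}=d_{ij}+d_{ji}-1$. For disjoint sets $J,J'$ of indices let
\[
e(J,J')=\sum_{i\in J,\ j\in J'}e_{ij},\qquad e(J)=e(J,J^c).
\]
Apply (D5) to the indicator vector of $J$, projected to $\fa$. This gives
\begin{equation}\label{eq:cut}
e(J)\leq2s_{\#J}\qquad(\#J\leq k).
\end{equation}
Let $F=\{1,\dots,k\}$ and $\bar F=\{n-k+1,\dots,n\}$. By (D2),
\[
\sum_{i<j}e_{ij}(u_i-u_j)=h_++h_--2\rho(u).
\]
Take $v$ generic and close to the vector in Theorem~\ref{thm:wolf}(i), with nearly the same value of $\psi_\Gamma$, and then take $\varepsilon$ small. We obtain $e(F)+e(\bar F)>4s_k-c_k$. By \eqref{eq:cut}, in every cell
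\begin{equation}\label{eq:big}
e(F)>2s_k-c_k.
\end{equation}

Let $F'$ be the set of $i\in F$ that are equivalent to some $i^*\notin F$, and let $F''=F\setminus F'$. By Lemma~\ref{lem:classes}, the map $i\mapsto i^*$ is well defined and injective. For $l\in F''$ and $i\in F'$, (D4) gives $|e_{li}-e_{li^*}|\leq2\varepsilon$. For $l\in F''$ and $j\notin F$ we have $e_{lj}\leq0$, since $l$ and $j$ are not equivalent. Hence
\[
e(F)-e(F')=e(F'',F^c)-e(F'',F')\leq2n^2\varepsilon .
\]
For $2n^2\varepsilon<c_k$, the bounds \eqref{eq:cut} and \eqref{eq:big} force $F'=F$. In particular, in every cell the indices $1$ and $2$ have distinct partners $1^*,2^*\notin F$, which may depend on the cell.

Suppose that $1\to2$ in some cell. Then $1\to l\to2$ for both $l=1^*$ and $l=2^*$. Pass through a wall. If the pair $\{1,2\}$ is affected, then for at least one of these two $l$ neither $\{1,l\}$ nor $\{l,2\}$ is affected. So $1\to2$ still holds. By (D3), $1\to2$ therefore holds in every cell, including a cell where $2\to1$. There $1$, $2$, and $1^*$ are equivalent, which contradicts Lemma~\ref{lem:classes}.
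\end{proof}

\subsection{A bound in terms of the first and last coordinates}

\begin{proposition}\label{prop:tent}
We have $\psi_\Gamma\leq\max\{q,2\rho-q\}$ on $\fa_+$.
\end{proposition}

\begin{proof}
Suppose that the inequality fails at $v$. We may take $v$ generic and, applying $\iota$ if necessary, assume $q(v)=nv_1$. For small $\varepsilon$,
\begin{equation}\label{eq:over}
h_+>nu_1,\qquad h_\pm>2\rho(u)-n\omega_m(u)\quad(1\leq m<n).
\end{equation}
By (D2), the second inequality has the following consequence in every cell:
\begin{equation}\label{eq:nocut}
\text{for each $1\leq m<n$ there are $i\leq m<j$ with $i\to j$.}
\end{equation}

\emph{Step 1.} Consider the cells in which all crossings of particle $1$ precede all other crossings. They are obtained by choosing $t_2,\dots,t_{n-1}$ freely and then $t_1$ very negative. In all of them, $1$ overtakes $2,\dots,n$ in this order. By (D1), the sets $\{j\colon1\to j\}$ and $\{j\colon j\to1\}$ are the same in all these cells. For each $2\leq b<n$, one of these cells has $\{b,b+1\}$ as its last crossing, so $b+1\to b$ there.

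It follows that $\{j\colon1\to j\}$ is an interval $\{1,\dots,m\}$. By transitivity and \eqref{eq:nocut}, $m=n$. So $\{j\colon j\to1\}$ is the equivalence class of $1$. It is not $\{1\}$, because $h_->2\rho(u)-n\omega_1(u)$. If it contains some $b$ with $2\leq b<n$, then it contains $b+1$. By Lemma~\ref{lem:classes} it is therefore $\{1,n\}$. In particular, in these cells $a\not\to n$ for $1<a<n$.

If $n=3$, then (D2) now gives $h_+\leq nu_1$, contrary to \eqref{eq:over}. Assume $n\geq4$.

\emph{Step 2.} Consider the cells in which all crossings of particle $n$ precede all other crossings. As in Step~1, $\{j\colon j\to n\}$ is the same in all of them and is an interval $\{m+1,\dots,n\}$. By transitivity and \eqref{eq:nocut}, $m=0$. So in these cells $a\to n$ for all $a$.

\emph{Step 3.} We interpolate between the two situations. Call $2,\dots,n-1$ the \emph{middle} particles. Take $t_1,t_{n-1}<0$, and take $t_2,\dots,t_{n-2}$ arbitrarily close to $0$. Then all crossings involving $1$ or $n$ precede the crossings among the middle particles. Outside a finite set of values of $r=t_1/t_{n-1}$, the order of the former crossings depends only on $r$. The order of the latter crossings can be chosen independently of $r$. By (D1), the set
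\[
J(r)=\{a\colon1<a<n,\ a\to n\}
\]
does not depend on this choice, and the relations among the middle particles do not depend on $r$.

Any middle pair $\{b,b+1\}$ can be made to cross last, so $J(r)$ is an interval $\{m+1,\dots,n-1\}$. It is empty for large $r$ by Step~1, and it contains all middle particles for small $r$ by Step~2.

The order of the crossings involving $1$ or $n$ changes only when $t_{1a}=t_{bn}$ for some middle $a$ and $b$. This happens at
\[
r=\frac{u_{n-1}-u_n}{u_1-u_2}\cdot\frac{u_1-u_a}{u_b-u_n}.
\]
Since $u$ is generic, these values are distinct. At each of them only the membership of $b$ in $J(r)$ can change. Hence $J(r)$ runs through all the intervals $\{m+1,\dots,n-1\}$.

Suppose that $a\to b$ for middle particles $a<b$. Choose $r$ with $J(r)=\{a+1,\dots,n-1\}$. Then $a\to b\to n$ but $a\notin J(r)$, which is absurd. So for large $r$, the only relations $i\to j$ with $i<j$ are those with $i=1$. By (D2), $h_+\leq nu_1$, contrary to \eqref{eq:over}.
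\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $q(v)\geq\rho(v)$, then $\psi_\Gamma(v)\leq q(v)$ by Proposition~\ref{prop:tent}. Let $q(v)<\rho(v)$ and suppose that $\psi_\Gamma(v)>\rho(v)$. We have $q(\vartheta)=n>n-1=\rho(\vartheta)$, so the segment from $v$ to $\vartheta$ contains a point $v'$ with $q(v')=\rho(v')$. By Proposition~\ref{prop:rankone}, $\psi_\Gamma(\vartheta)>\rho(\vartheta)$. Concavity gives $\psi_\Gamma(v')>\rho(v')$, which contradicts Proposition~\ref{prop:tent}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
Suppose that $\Gamma$ is not a lattice. We show that each condition fails.

(i) We have $q(v)\leq\frac n2(v_1-v_n)\leq\frac n{\sqrt2}\|v\|$. For $n\geq7$, $n^2/2\leq n(n^2-1)/12=\|\rho\|^2$. So $\delta_\Gamma\leq\|\rho\|$.

(ii) Both $\rho(v)=\sum_m\omega_m(v)$ and $nv_1$ are at most $\frac{n(n-1)}2v_1$. By \eqref{eq:series}, $\sum_\gamma\|\gamma\|^{-s}$ converges for every $s>n(n-1)/2$.

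(iii) If $v_1=v_2$, then $\omega_2(v)=2\omega_1(v)$, so $\rho(v)=\sum_m\omega_m(v)\geq n\min_m\omega_m(v)=q(v)$. Hence $\psi_\Gamma(v)\leq\rho(v)$. The other case follows by applying $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spec}]
If $\psi_\Gamma\leq\rho$, take $c=0$. Otherwise Proposition~\ref{prop:rankone} gives $\mu_\Gamma=c\vartheta$, and Theorem~\ref{thm:main} gives $n-1+2c=\psi_\Gamma(\vartheta)\leq n$. In this case the maximum $\delta'$ of $\psi_\Gamma-\rho$ on the unit sphere is $\sqrt2\,c$. In both cases the claim follows from the formula $\min\sigma(\Delta)=\|\rho\|^2-\max(0,\delta')^2$ of Wolf and Zhang \cite{WZ}.
\end{proof}

\end{document}
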